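\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Span}{span}

\title{Ternary sumsets in multiplicative subgroups and character sums below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{sumset, multiplicative subgroup, character sum, polynomial method}
\subjclass[2020]{11B30, 11L40, 11P70, 11T06}

\begin{document}

\begin{abstract}
We prove a three-set version of the Hanson--Petridis inequality: if $A+B+C$ lies in a proper multiplicative subgroup $H$ of $\F_p$, then $|A||B||C|\ll |H|$. The proof tolerates any proportion of exceptions smaller than $1/4$. As a result, the sum of the Legendre symbols of $a+b+c$ over three arbitrary sets has absolute value at most $(\frac12+o(1))|A||B||C|$ as soon as $|A||B||C|/p\to\infty$. We obtain the same saving for polynomials of fixed odd degree over intervals and subgroups whose size is large compared with $p^{1/3}$.
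\end{abstract}

\maketitle

\section{Introduction}

In this paper $p$ is an odd prime and $d\ge2$ is a divisor of $p-1$. We write $S_d$ for the group of nonzero $d$-th powers in $\F_p$, $t=\frac{p-1}{d}$ for its order, and $\chi$ for the Legendre symbol modulo $p$. All sets are nonempty.

S\'ark\"ozy \cite{S12} conjectured that $S_2$ is not a nontrivial sumset when $p$ is large, and he proved the corresponding statement for three summands. Yip \cite{Y24} extended the ternary statement to all sufficiently large proper subgroups of $\F_p^*$. The conjecture itself was proved by Kalmynin \cite{K25}, and Rudnev and Tyrrell \cite{RT26} classified the decompositions $S_d=A+B$ for every $d$. These developments start from the inequality of Hanson and Petridis \cite{HP}:
\begin{equation}\label{eq:HP}
A+B\subset S_d\cup\{0\}\quad\Longrightarrow\quad |A||B|\le |S_d|+|A\cap(-B)|.
\end{equation}

Behind the decomposition problem lies a harder question: how strongly can a sumset be concentrated in $S_d$? The Paley graph conjecture predicts that the sums $a+b$ are equidistributed among the cosets of $S_d$, for fixed $d$, once $|A|,|B|>p^{\epsilon}$. The classical estimates, and also \eqref{eq:HP}, say nothing about sets much smaller than $\sqrt p$. A third summand has so far helped only slightly. Hanson \cite{H17} proved that $\sum\chi(a+b+c)=o(|A||B||C|)$ for sets of size at least $\delta\sqrt p$, with $\delta>0$ fixed, and Shkredov and Volostnov \cite{SV17} gave a quantitative version at the scale $p^{1/2+o(1)}$. Very recently, Cochrane \cite{C26} broke the square-root barrier by showing that $A+B\subset S_d\cup\{0\}$ implies $\min\{|A|,|B|\}<10|S_d|^{2/5}$. His theorem requires every sum to lie in $S_d\cup\{0\}$, so for character sums it shows that the trivial bound is not attained.

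For three summands we reach the exponent $1/3$, with no logarithmic loss, and we save a factor of $2$ in the character sum throughout this range. Our first result is the three-set analogue of \eqref{eq:HP}.

\begin{thm}\label{thm:HP3}
If $A,B,C\subset\F_p$ and $A+B+C\subset S_d\cup\{0\}$, then
$$|A||B||C|\le 4\cdot10^8\,|S_d|.$$
\end{thm}

This is sharp up to the constant, as $A=S_d$ and $B=C=\{0\}$ show, and it fails over $\F_{p^2}$; see Example~\ref{ex:square}. Inequality \eqref{eq:HP} only controls $|A||B+C|$, and $|B+C|$ may be as small as $|B|+|C|-1$.

Next we turn to character sums. Vinogradov's bound \eqref{eq:Vin} for two sets becomes nontrivial when $|A||B|$ exceeds $p$. The following estimate becomes nontrivial when $|A||B||C|$ exceeds a constant multiple of $p$.

\begin{thm}\label{thm:trilinear}
For all $A,B,C\subset\F_p$ and all real weights $\alpha_a,\beta_b,\gamma_c\in[-1,1]$,
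$$
\bigg|\sum_{a\in A}\sum_{b\in B}\sum_{c\in C}\alpha_a\beta_b\gamma_c\,\chi(a+b+c)\bigg|\le\bigg(\frac12+O\bigg(\Big(\frac{p}{|A||B||C|}\Big)^{1/5}\bigg)\bigg)|A||B||C|.
$$
\end{thm}

In particular, for any three sets whose sizes are large compared with $p^{1/3}$, each of the two quadratic classes receives at least about a quarter of the sums $a+b+c$.

Both theorems follow from a stronger statement, for which we need two definitions. We say that $\Phi(a,b,c)$ is \emph{admissible of degree $n$} if there is $f\in\F_p[X]$ of degree $n$, with $d\nmid n$, such that one of the following holds:
\begin{itemize}
\item $\Phi(a,b,c)=f(a+b+c)$;
\item $\Phi(a,b,c)=f(abc)$ and $f(0)\ne0$.
\end{itemize}
Given $A,B\subset \F_p$ and $c\in\F_p$, we define the \emph{agreement at $c$} by
$$
\rho(c)=\max_{\varphi:A\to\F_p^*,\ \psi:B\to\F_p^*}\frac{\big|\{(a,b)\in A\times B:\Phi(a,b,c)\in\varphi(a)\psi(b)S_d\}\big|}{|A||B|}.
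$$

\begin{thm}\label{thm:main}
Let $\Phi$ be admissible of degree $n$ and let $L$ be a positive integer. If $A,B\subset\F_p$ satisfy $|A|,|B|\ge L^2$ and $|A||B|\le|S_d|$, then
$$
\sum_{c\in\F_p}\max\Big\{\rho(c)-\frac34-\frac{5n}{L},\,0\Big\}\le 5n^3L^4\frac{|S_d|}{|A||B|}.
$$
\end{thm}

Since $\varphi$ and $\psi$ may depend on $c$, this is also a statement about double sums. Fix $\epsilon>0$ and $0<\eta<1/2$, and let $A$ and $B$ have size about $p^{1/2-\eta}$. Then for all but $O_\epsilon(p^{2\eta})$ shifts $c$, we have $|\sum\alpha_a\beta_b\chi(a+b+c)|\le(\frac12+\epsilon)|A||B|$ simultaneously for all weights in $[-1,1]$.

Theorem~\ref{thm:main} also applies to sums in one variable that are too short for the Weil bound.

\begin{cor}\label{cor:short}
Let $f\in\F_p[X]$ have odd degree $n$. Let $I\subset\F_p$ be either an interval or, provided $f(0)\neq0$, a multiplicative subgroup. If $|I|\le\sqrt p$, then
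$$
\bigg|\sum_{x\in I}\chi(f(x))\bigg|\le\bigg(\frac12+O\bigg(n^3\Big(\frac{p}{|I|^3}\Big)^{1/7}\bigg)\bigg)|I|.
$$
\end{cor}

For intervals and linear $f$, Burgess' theorem \cite{B57} is stronger, but it does not cover general polynomials. For subgroups of size about $\sqrt p$, a nontrivial estimate for linear $f$ was asked for by Bourgain; see \cite{Ch10}.

These results fall short of the Paley graph conjecture. The constant $1/2$ should be $0$, and the argument does not give this; see Remark~\ref{rem:limit}. The third variable is also essential to the proof, so we do not improve Cochrane's bound for two arbitrary sets.

\medskip
\textbf{Notation.} Constants implied by $O$ and $\ll$ are absolute unless a subscript indicates otherwise. Dimensions and tensor products are over $\F_p$ unless another field is named.

\medskip
\textbf{Structure of the paper.} Section~\ref{sec:prelim} contains the algebraic lemmas. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}. In Section~\ref{sec:app} we deduce Theorem~\ref{thm:HP3}, Theorem~\ref{thm:trilinear} and Corollary~\ref{cor:short}.

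\section{Preliminaries}\label{sec:prelim}

\subsection{Estimates for two sets}
We use two known results, and only to dispose of ranges in which two of the sets are already large. One is \eqref{eq:HP}, which is \cite[Theorem 1.2]{HP}. The other is Vinogradov's bound \cite[Chapter V]{V54}: if $|\alpha_a|,|\beta_b|\le1$, then
\begin{equation}\label{eq:Vin}
\bigg|\sum_{a\in A}\sum_{b\in B}\alpha_a\beta_b\,\chi(a+b)\bigg|\le\sqrt{p|A||B|}.
\end{equation}

For the rest of this section, $n\ge1$ and $L>20n$ are integers, and
\begin{equation}\label{eq:e}
e=\Big\lfloor\frac{L-n+1}{2}\Big\rfloor .
\end{equation}

\subsection{Rings of Taylor expansions}
For $A\subset\F_p$ and an integer $K\ge1$, put
$$
R_A=\F_p[u]\Big/\Big(\prod_{a\in A}(u-a)^K\Big)=\prod_{a\in A}\F_p[u]/(u-a)^K.
$$
Let $U\in R_A$ be the element that equals the constant $a$ in the factor indexed by $a$. Then $(u-U)^K=0$, and $U=u^p$ if $K\le p$. The first lemma says that $u$ and $U$ behave like independent variables until their monomials nearly fill $R_A$. Its proof is the Wronskian argument of Guruswami and Kopparty \cite{GK16}, which is also used in \cite{C26}.

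\begin{lem}\label{lem:wronskian}
Let $1\le D\le p$, $|A|>L$ and $(|A|-L)(K-L)\ge LD$. Then the elements $u^iU^j$ with $0\le i<D$ and $0\le j<L$ are linearly independent in $R_A$.
\end{lem}

\begin{proof}
Otherwise there is a nonzero polynomial $Q(u,y)=\sum_{j<L}Q_j(u)y^j$ with $\deg Q_j<D$ such that $(u-a)^K\mid Q(u,a)$ for all $a\in A$. Choose a basis of the span of the $Q_j$ consisting of monic polynomials of distinct degrees, and let $W$ be its Wronskian. There are at most $L$ of these degrees, and they are distinct modulo $p$. Their Vandermonde determinant is therefore nonzero, and it is the leading coefficient of $W$. So $W\ne0$ and $\deg W<LD$.

For more than $|A|-L$ elements $a\in A$, the polynomial $Q(u,a)$ is a nonzero member of the span. Computing the Wronskian in a basis that contains it shows that $(u-a)^{K-L}\mid W$. Hence $\deg W\ge(|A|-L)(K-L)\ge LD$, a contradiction.
\end{proof}

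We now choose $D$ and $K$ so that these monomials nearly span $R_A$, and so that the subspace
$$
E_A=\Span\{u^iU^j:0\le i<D,\ 0\le j<e\}
$$
is nearly invariant under multiplication by polynomials in $u$ of a prescribed degree $s$.

\begin{lem}\label{lem:parameters}
Let $s\le np$ be an integer and suppose that $L^2\le|A|\le\min\{s,p/L\}$. Put
$$
D=\min\{p,Ls\},\qquad K=L+\Big\lceil\frac{LD}{|A|-L}\Big\rceil,\qquad M=\dim R_A=|A|K.
$$
Then the conclusion of Lemma~\ref{lem:wronskian} holds, and moreover:
\begin{enumerate}
\item $D\ge L^3$ and $LD\le M\le(L+3)D$;
\item $\min\{p,s\}/|A|\le K\le 2L^2s/|A|$ and $K\le D\le p$;
\item there is a subspace $E_A^0\subset R_A$ of dimension at least $(e-n)D$ such that $u^iE_A^0\subset E_A$ for $0\le i\le s$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma~\ref{lem:wronskian} applies by the choice of $K$, and it gives $M\ge LD$. We have $D\ge L|A|\ge L^3$ and $|A|/(|A|-L)\le L/(L-1)$. Thus
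$$
M\le(L+1)|A|+\frac{L^2}{L-1}D\le\Big(1+\frac1L+L+1+\frac1{L-1}\Big)D\le(L+3)D.
$$
This proves (1), and (2) follows on dividing by $|A|$.

If $D=Ls$, take $E_A^0=\Span\{u^iU^j:i<D-s,\ j<e\}$, which has dimension $e(D-s)\ge(e-1)D$. If $D=p$, then $U=u^p$ shows that $E_A=\Span\{u^i:i<ep\}$, and we take $E^0_A=\Span\{u^i:i<(e-n)p\}$.
\end{proof}

\subsection{Pad\'e approximation in two variables}
The next lemma is the source of nonvanishing in our argument. It reduces to the classical fact that a binomial series has no unexpectedly good rational approximations.

\begin{lem}\label{lem:pade}
Let $\tau$ be a positive integer such that $n\tau\not\equiv j\pmod p$ for all integers $|j|<L$. Let $P_0(X,Y)$ be either $f(XY)$, where $\deg f=n$ and $f(0)=1$, or $(1+X+Y)^n$. Suppose that $F,G\in\F_p[X,Y]/(X^L,Y^L)$ satisfy
$$
\deg_XF<e,\qquad\deg_YG<e,\qquad P_0^\tau F=G.
$$
Then $F=G=0$.
\end{lem}

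\begin{proof}
First let $P_0=f(XY)$ and put $y=XY$. Multiplication by $P_0^\tau$ is invertible and preserves the grading in which $X^iY^j$ has degree $i-j$. So if there is a nonzero solution, there is one with $F$ and $G$ both nonzero and homogeneous of the same degree $r$. Write $F=X^rg(y)$ and $G=X^rh(y)$ if $r\ge0$, and use $Y^{-r}$ in place of $X^r$ if $r<0$. With $m=L-|r|$, in both cases
$$
f^\tau g\equiv h\pmod{y^m},\qquad \deg g+\deg h\le2e-|r|-2\le m-n-1.
$$
Differentiating the congruence shows that $y^{m-1}$ divides
$$
f\cdot(gh'-g'h)-\tau f'gh.
$$
This polynomial has degree at most $n-1+\deg g+\deg h\le m-2$, so it is zero. However, its coefficient of $y^{n-1+\deg g+\deg h}$ is a nonzero multiple of $\deg h-\deg g-n\tau$, which is nonzero in $\F_p$. This is a contradiction.

Now let $P_0=(1+X+Y)^n$. Put $X_1=-X/(1+X)$ and $Y_1=Y/(1+Y)$. Our ring is also $\F_p[X_1,Y_1]/(X_1^L,Y_1^L)$, and
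$$
1+X+Y=(1+X)(1+Y)(1+X_1Y_1).
$$
The products $X^i(1+X)^{e-1-i}$ with $0\le i<e$ form a basis of the polynomials in $X$ of degree less than $e$. Hence $F=(1+X)^{e-1}F_1$ with $\deg_{X_1}F_1<e$, and likewise $G=(1+Y)^{e-1}G_1$ with $\deg_{Y_1}G_1<e$. The equation becomes
$$
(1+X_1Y_1)^{n\tau}\cdot(1+Y)^{n\tau-e+1}F_1=(1+X)^{-n\tau-e+1}G_1.
$$
Multiplication by a power of $1+Y$ does not increase the degree in $X_1$, and multiplication by a power of $1+X$ does not increase the degree in $Y_1$. The argument of the first case, with the polynomial $1+y$ and the exponent $n\tau$, now gives $F_1=G_1=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

As in Stepanov's method, we construct a nonzero polynomial with many zeros. Ours is a minor of a matrix $T(x)$ whose rank drops at every point of large agreement.

The entries of $T(x)$ will have degree only about $t/(|A||B|)$, for the following reason. A polynomial of degree $t$ is determined by its Taylor expansions to order about $t/|A|$ at the points of $A$. After normalization, the expansions of a $t$-th power to this order have degree about $t/|A|$ in the other variables. Expanding a second time, at the points of $B$, lowers the degree to about $t/(|A||B|)$. Normalized expansions to order about $t/|A|$ are also the starting point of Cochrane \cite{C26}, who combines them with products over pairs of elements of $B$. The new step here is to iterate the expansion.

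\subsection{The matrix}
The theorem is trivial if $L\le20n$, so assume that $L>20n$ and define $e$ by \eqref{eq:e}. Note that $t\ge|A||B|\ge L^4$. If $nt\equiv j\pmod p$ with $|j|<L$, then $p\mid dj+n$. Since $|dj+n|<2dL<p$, this forces $d\mid n$, which is excluded. So Lemma~\ref{lem:pade} applies with $\tau=t$.

Multiplying $f$ by a nonzero constant does not change $\rho$. If $\Phi=f(a+b+c)$, we take $f$ monic and set
$$
P(u,v,x)=x^nf(u+v+1/x),\qquad P_0(X,Y)=(1+X+Y)^n,\qquad \mu=1.
$$
If $\Phi=f(abc)$, we take $f(0)=1$ and set
$$
P(u,v,x)=f(uvx),\qquad P_0(X,Y)=f(XY),\qquad \mu=2.
$$
In both cases $P$ is a polynomial with the following properties.
\begin{itemize}
\item[(P1)] It has degree at most $n$ in each variable, and $P(u,v,0)=1$.
\item[(P2)] For all $a,c\in\F_p$, the polynomial $P(a,v,c)\in\F_p[v]$ is nonzero.
\item[(P3)] $P(u,v,z^\mu)=P_0(zu,zv)+zP_1(z,zu,zv)$ for some polynomial $P_1$.
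\end{itemize}

Apply Lemma~\ref{lem:parameters} to $A$ with $s=nt$, which is allowed because $|A|\le t/L^2$. This gives $D,K,M$ and $E_A^0,E_A\subset R_A$. Since $|B|\le t/|A|\le K\le p$ and $|B|\le t/L^2$, we may then apply the lemma to $B$ with $s=nK$. We denote the resulting objects by $D',K',M'$ and $E_B^0,E_B\subset R_B$, and we write $v,V\in R_B$ for the counterparts of $u,U$. By Lemma~\ref{lem:parameters}(2),
\begin{equation}\label{eq:K'}
K'\le\frac{2L^2nK}{|B|}\le\frac{4n^2L^4t}{|A||B|}.
\end{equation}

Let $R=R_A\otimes R_B$ and $N=\dim R=MM'$. The ring $R$ is the product of the local rings
$$
R_{a,b}=\F_p[u,v]/\big((u-a)^K,(v-b)^{K'}\big),\qquad(a,b)\in A\times B,
$$
each of dimension $KK'$. Consider the subspaces
$$
\cF=E_A\otimes R_B,\qquad\cG=R_A\otimes E_B
$$
of $R$, and the following elements of $R[x]$:
$$
Z_0=P(U,V,x),\qquad Z_1=P(U,v,x),\qquad Z_2=P(u,v,x).
$$
We have $(Z_1-Z_0)^{K'}=0$ and $(Z_2-Z_1)^K=0$, because these differences are divisible by $v-V$ and $u-U$ respectively. Define a linear map $T(x):\cF\oplus\cG\to R$, depending on $x$, by
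$$
T(x)(F,G)=Z_0^{K'}F-\bigg(\sum_{0\le j<K'}\binom tj(Z_1-Z_0)^jZ_0^{K'-j}\bigg)G.
$$
Its matrix entries are polynomials in $x$ of degree at most $nK'$. Wherever $Z_0$ is invertible, the binomial theorem gives
\begin{equation}\label{eq:T}
T(x)(F,G)=Z_0^{K'}\big(F-(Z_1/Z_0)^tG\big).
\end{equation}

\subsection{The kernel at points of large agreement}
We handle the exceptional pairs with an error locator in two variables, a device taken from the low-degree test of Polishchuk and Spielman \cite{PS94}.

\begin{prop}\label{prop:special}
Let $c\in\F_p$, $\varphi:A\to\F_p^*$ and $\psi:B\to\F_p^*$. Suppose that $P(a,b,c)^t=\varphi(a)\psi(b)$ for exactly $\theta|A||B|$ pairs $(a,b)\in A\times B$. Then
$$
\dim\ker T(c)\ge\Big(\theta-\frac34-\frac{3n+3/2}{L}\Big)N.
$$
\end{prop}

\begin{proof}
Call these pairs good and the others bad. Throughout the proof, $Z_0,Z_1,Z_2$ are evaluated at $x=c$. Each of them is a unit in $R_{a,b}$ if and only if $P(a,b,c)\ne0$. We view $\varphi$ and $\psi$ as units of $R_A$ and $R_B$ that are constant on each factor. Put
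$$
W=\sum_{0\le j<K}\binom tj(Z_2-Z_1)^jZ_1^{K-j},
$$
so that $W=Z_1^K(Z_2/Z_1)^t$ wherever $Z_1$ is a unit.

The element $Z_2^t$ is a polynomial of degree at most $nt$ in $u$ with coefficients in $R_B$. The elements $W$ and $Z_1^K$ are polynomials of degree at most $nK$ in $v$ with coefficients in $R_A$. So Lemma~\ref{lem:parameters}(3) gives
\begin{equation}\label{eq:inclusions}
Z_2^t(E_A^0\otimes R_B)\subset\cF,\qquad W(R_A\otimes E_B^0)\subset\cG,\qquad Z_1^K(R_A\otimes E_B^0)\subset\cG.
\end{equation}
By (P2), at most $n|A|$ pairs satisfy $P(a,b,c)=0$. Hence multiplication by $Z_1^K$ on $R$ has a kernel of dimension at most $nMK'\le nMD'$. It follows that $Z_1^K(R_A\otimes E_B^0)$ has codimension at most $2nMD'$ in $\cG$.

Let $\mathcal L$ be the space of all
$$
\Lambda\in(E_A^0\otimes E_B)\cap Z_1^K(R_A\otimes E_B^0)
$$
whose component in $R_{a,b}$ is zero for every bad pair. Since $E_A^0\otimes E_B\subset\cG$, we have
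$$
\dim\mathcal L\ge(e-n)eDD'-2nMD'-(1-\theta)N.
$$
Here $(e-n)e\ge L(L-4n)/4$. Lemma~\ref{lem:parameters}(1) gives $DD'\ge N/(L+3)^2\ge(1-6/L)N/L^2$ and $MD'\le N/L$. Therefore
\begin{equation}\label{eq:dimL}
\dim\mathcal L\ge\Big(\theta-\frac34-\frac{3n+3/2}{L}\Big)N.
\end{equation}

Given $\Lambda\in\mathcal L$, write $\Lambda=Z_1^K\Lambda_1$ with $\Lambda_1\in R_A\otimes E_B^0$, and set
$$
F=\psi^{-1}Z_2^t\Lambda,\qquad G=\varphi W\Lambda_1.
$$
Then $F\in\cF$ and $G\in\cG$ by \eqref{eq:inclusions}, because $\cF$ is an $R_B$-module and $\cG$ is an $R_A$-module. We check that $T(c)(F,G)$ vanishes in each $R_{a,b}$.
\begin{itemize}
\item If $(a,b)$ is good, then $Z_0^t=\varphi\psi$ in $R_{a,b}$. Thus $(Z_1/Z_0)^tG=\psi^{-1}Z_2^tZ_1^K\Lambda_1=F$, and \eqref{eq:T} applies.
\item If $(a,b)$ is bad and $P(a,b,c)\ne0$, then $\Lambda$ and $\Lambda_1$ vanish in $R_{a,b}$, and so do $F$ and $G$.
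\item If $P(a,b,c)=0$, then $Z_0=0$ in $R_{a,b}$, and every term in the definition of $T(c)$ is divisible by $Z_0$.
\end{itemize}
Finally, the linear map $\Lambda\mapsto F$ is injective on $\mathcal L$, since $\psi^{-1}Z_2^t$ is a unit at every good pair. So the projection of $\ker T(c)$ to $\cF$ has dimension at least $\dim\mathcal L$, and \eqref{eq:dimL} completes the proof.
\end{proof}

\subsection{The generic kernel}
We next show that $T(x)$ is almost injective over $\F_p(x)$. Expanding at $x=0$ will turn a kernel vector into a solution of the equation in Lemma~\ref{lem:pade}.

\begin{prop}\label{prop:generic}
The kernel of $T(x)$ has dimension at most $N/L^2$ over $\F_p(x)$.
\end{prop}

\begin{proof}
Let
$$
\cG_1=R_A\otimes\Span\{v^kV^j:0\le k<D'-2L,\ 0\le j<e\}.
$$
Its codimension in $\cG$ is $2LeM\le L^2M\le N/L^2$, as $M'\ge L^4$. It is therefore enough to show that there is no nonzero kernel vector $(F,G)$ with $G\in\cG_1\otimes\F_p(x)$. Suppose that there is one. By (P1), $Z_0$ is invertible in $R\otimes\F_p(x)$, so \eqref{eq:T} gives
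\begin{equation}\label{eq:generic}
Z_0^tF=Z_1^tG.
\end{equation}
We substitute $x=z^\mu$ and regard this as an equation in $R((z))$.

For $0\le i\le L-2$, let $R_A^{(i)}=\Span\{u^kU^i:0\le k<D\}$. By Lemma~\ref{lem:wronskian}, the sum of these spaces is direct and has a complement $R_A^{(L-1)}$ that contains $u^kU^{L-1}$ for all $0\le k<D$. Define $R_B^{(j)}$ in the same way, and put
$$
\cO=\bigoplus_{0\le i,j<L}z^{i+j}\big(R_A^{(i)}\otimes R_B^{(j)}\big)[[z]].
$$
Then $z^{2L-2}R[[z]]\subset\cO\subset R[[z]]$. We identify $\cO/z\cO$ with the vector space $R$ by taking the coefficient of $z^{i+j}$ in the summand indexed by $(i,j)$. Each of $\cF$, $\cG$ and $\cG_1$ is the direct sum of its intersections with the spaces $R_A^{(i)}\otimes R_B^{(j)}$. After multiplying by a power of $z$, we may assume that $F,G\in\cO$ and that their reductions $\bar F\in\cF$ and $\bar G\in\cG$ are not both zero.

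Multiplication by $zU$ preserves $\cO$. On $\cO/z\cO$ it induces the operator $X$ that acts on the first tensor factor as multiplication by $U$ on $R_A^{(i)}$ for $i\le L-2$, and as zero on $R_A^{(L-1)}$. In the same way, $zV$ induces an operator $Y$ on the second tensor factor.

We claim that $(zv)^kG\in z\cO$ for every $k\ge1$. For $k\le2L$ this holds because $v^kG\in\cO$, by the definition of $\cG_1$. For $k>2L$ it holds because $z^kR[[z]]\subset z\cO$. Using this claim and (P3), we reduce \eqref{eq:generic} modulo $z\cO$ and obtain
\begin{equation}\label{eq:reduced}
P_0(X,Y)^t\bar F=P_0(X,0)^t\bar G=:G^*.
\end{equation}
Both operators here are unipotent, so $\bar F\neq0$. Also $G^*\in\cG$, because $X$ preserves $\cG$.

As a module over $\F_p[X]$, the space $R_A$ is the direct sum of $D$ copies of $\F_p[X]/(X^L)$, generated by $1,u,\dots,u^{D-1}$, and a remaining summand killed by $X$. The subspace $E_A$ is the direct sum of the polynomials of degree less than $e$ in the $D$ copies. The same description holds for $R_B$ and $E_B$. Taking tensor products decomposes $R$ into summands that are invariant under $X$ and $Y$, compatibly with $\cF$ and $\cG$.

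Choose a summand in which $\bar F$ has a nonzero component. By \eqref{eq:reduced}, so does $G^*$. Since $\bar F\in\cF$, the first factor of this summand is a copy of $\F_p[X]/(X^L)$. Since $G^*\in\cG$, the second factor is a copy of $\F_p[Y]/(Y^L)$. The components of $\bar F$ and $G^*$ thus form a nonzero solution of the equation in Lemma~\ref{lem:pade} with $\tau=t$, which is impossible.
\end{proof}

\subsection{Counting zeros}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r\le N$ be the rank of $T(x)$ over $\F_p(x)$, and let $\Delta(x)$ be a nonzero $r\times r$ minor. Then $\deg\Delta\le nK'N$. If $T(c)$ has rank $r-k$, then $(x-c)^k\mid\Delta$, since constant column operations make $k$ columns of the submatrix divisible by $x-c$. By Propositions~\ref{prop:special} and~\ref{prop:generic}, a point $c$ as in Proposition~\ref{prop:special} is therefore a zero of $\Delta$ of multiplicity at least
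$$
\Big(\theta-\frac34-\frac{3n+3/2}{L}-\frac1{L^2}\Big)N\ge\Big(\theta-\frac34-\frac{5n}{L}\Big)N.
$$

Now raise the condition $\Phi(a,b,c)\in\varphi(a)\psi(b)S_d$ to the power $t$. If $\Phi=f(abc)$, we see that Proposition~\ref{prop:special} applies at the point $c$ with $\theta\ge\rho(c)$. If $\Phi=f(a+b+c)$ and $c\ne0$, then $\Phi(a,b,c)=c^nP(a,b,1/c)$, so it applies at the point $1/c$ with $\theta\ge\rho(c)$. The omitted value $c=0$ contributes at most $1/4$ to the sum in the theorem. Comparing the number of zeros of $\Delta$ with its degree and using \eqref{eq:K'}, we conclude that
$$
\sum_{c\in\F_p}\max\Big\{\rho(c)-\frac34-\frac{5n}{L},\,0\Big\}\le nK'+\frac14\le\frac{5n^3L^4t}{|A||B|}.
$$
\end{proof}

\section{Ternary sumsets and character sums}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:HP3}]
Assume that $|A|\ge|B|\ge|C|$ and, as we may, that $|A|\ge2$. Applying \eqref{eq:HP} to $A+c$ and $B$ for some $c\in C$ gives $|A||B|\le t+|B|$, and hence $|A||B|\le2t$. Let $L=40$. If $|C|\le4L^2$, we are done.

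Otherwise choose $A'\subset A$ with $|A'|=\lfloor|A|/2\rfloor\ge|A|/3$. Theorem~\ref{thm:main} applies to $A'$, $B$ and $\Phi=a+b+c$. For $c\in C$, at most $|A'|$ pairs in $A'\times B$ have $a+b+c=0$, so $\rho(c)\ge1-1/|B|\ge39/40$. Each $c\in C$ therefore contributes at least $1/10$ to the sum, and
$$
\frac{|C|}{10}\le\frac{15\cdot40^4\,t}{|A||B|}.
$$
Since $150\cdot40^4<4\cdot10^8$, the theorem follows.
\end{proof}

\begin{ex}\label{ex:square}
Every element of $\F_p$ is a square in $\F_{p^2}$. The sets $A=B=C=\F_p$ have $|A||B||C|=p^3$, while $\F_{p^2}$ has only $(p^2-1)/2$ nonzero squares. So Theorem~\ref{thm:HP3} does not extend to all finite fields. In the proof, the obstruction is the condition $D\le p$ in Lemma~\ref{lem:wronskian}.
\end{ex}

For the Legendre symbol, Theorem~\ref{thm:main} takes the following form.

\begin{lem}\label{lem:sum}
Let $d=2$, and let $\Phi,n,L,A,B$ be as in Theorem~\ref{thm:main}. For every $C\subset\F_p$ and all weights $\alpha_a,\beta_b,\gamma_c\in[-1,1]$,
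$$
\frac{1}{|A||B||C|}\bigg|\sum_{a,b,c}\alpha_a\beta_b\gamma_c\,\chi(\Phi(a,b,c))\bigg|\le\frac12+\frac{11n}{L}+\frac{5n^3L^4p}{|A||B||C|}.
$$
\end{lem}

\begin{proof}
The sum is affine in each weight, so we may assume that all weights are $\pm1$ and that the sum is nonnegative. Fix $c$. The summand equals $1$ for at most $\rho(c)|A||B|$ pairs $(a,b)$, and it equals $0$ for at most $n|A|$ pairs. All other summands equal $-1$. The average over $(a,b)$ is thus at most $2\rho(c)-1+n/|B|$. Now sum over $c\in C$ and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trilinear}]
Assume that $|A|\ge|B|\ge|C|$ and that the sum is nonnegative. Put $\kappa=|A||B||C|/p$. We may suppose that $\kappa$ exceeds a large absolute constant. If $|A||B|\ge4p$, the result follows by applying \eqref{eq:Vin} for each $c$.

So let $|A||B|<4p$. Then $\kappa/4<|C|\le|B|<2\sqrt p$. In particular $p$ is large, and $t=\frac{p-1}{2}\ge p/3\ge|B|$. Put $k=\min\{|A|,\lfloor t/|B|\rfloor\}$. Then $k|B|\le t$ and $k\ge|A|/24\ge\kappa/96$. Let $A'$ consist of $k$ elements of $A$ with the largest contributions to the sum. Replacing $A$ by $A'$ does not decrease the average value of the summand. Lemma~\ref{lem:sum} applies to $A',B,C$ with $L=\lfloor\kappa^{1/5}\rfloor$, and it bounds this average by
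$$
\frac12+\frac{11}{L}+\frac{120L^4}{\kappa}=\frac12+O(\kappa^{-1/5}).
$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:short}]
Let $S$ be the sum in question and let $\kappa=|I|^3/p$, so that $\kappa\le|I|$. We may again suppose that $\kappa$ is large.

If $I$ is an interval, put $L=\lfloor\kappa^{1/7}\rfloor$ and $h=\lfloor|I|/L\rfloor$, and take $A=B=\{1,\dots,h\}$ and $C=I$. Then $h\ge L^2$ and $h^2\le\frac{p-1}{2}$. For all $a\in A$ and $b\in B$ we have $\sum_{c\in I}\chi(f(a+b+c))=S+O(h)$. Lemma~\ref{lem:sum} gives
$$
\frac{|S|}{|I|}\le\frac12+O\Big(\frac nL+\frac{n^3L^6}{\kappa}\Big)=\frac12+O(n^3\kappa^{-1/7}).
$$

If $I$ is a subgroup, put $L=\lfloor\kappa^{1/5}\rfloor$, let $A=B$ be a subset of $I$ of size $\lfloor|I|/2\rfloor$, and take $C=I$. Now $\sum_{c\in I}\chi(f(abc))=S$ for all $a\in A$ and $b\in B$. Lemma~\ref{lem:sum} gives $|S|/|I|\le\frac12+O(n^3\kappa^{-1/5})$, which is stronger than required.
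\end{proof}

\begin{rem}\label{rem:limit}
The threshold $3/4$ in Theorem~\ref{thm:main}, and with it the constant $1/2$ in Theorem~\ref{thm:trilinear}, comes from a dimension count. If $\cF$ and $\cG$ occupy proportions $\sigma_1$ and $\sigma_2$ of $R$, then $T(x)$ can be nearly injective only when $\sigma_1+\sigma_2\le1+o(1)$. The error locator is taken from $\cF\cap\cG=E_A\otimes E_B$, which occupies the proportion $\sigma_1\sigma_2\le1/4+o(1)$. So no other choice of these proportions allows more exceptional pairs. We leave open whether there is $\eta>0$ such that $\sum\chi(a+b+c)=o(|A||B||C|)$ for all sets of size at least $p^{1/2-\eta}$.
\end{rem}

\end{document}
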